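# Rational points of rationally connected varieties over function fields of $p$-adic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be the function field of a curve over a complete discretely valued field of characteristic zero. Over such a field, unramified cohomology gives reciprocity obstructions analogous to the Brauer–Manin obstruction. We show that they do not account for all failures of the Hasse principle on geometrically rational surfaces. For every odd $p$, we construct a conic bundle surface over $\mathbb Q_p(t)$ with points over all henselizations, no reciprocity obstruction, and no rational point. We also determine an obstruction which does suffice: a smooth projective rationally connected $F$-variety has a rational point if and only if it has points over the patches of a model which are $R$-equivalent on the overlaps. This gives the Hasse principle for universal torsors on quartic del Pezzo surfaces.

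## 1. Introduction

Let $k$ be a complete discretely valued field of characteristic $0$, with valuation ring $\mathcal O$, and let $F$ be the function field of a $k$-curve. Let $\Omega$ be the set of nontrivial valuations of $F$, of any rank, whose ring contains $\mathcal O$. For $v\in\Omega$, let $F_v$ be the henselization.

Let $X$ be a smooth projective $F$-variety and let $\alpha\in H^i_{\rm nr}(X,M)$, where $M$ is a torsion Galois module. If a family of points $P_v\in X(F_v)$ comes from $X(F)$, then $(\alpha(P_v))_v$ comes from $H^i(F,M)$ and satisfies the reciprocity laws of $F$. This defines the *reciprocity obstructions* to the existence of a rational point. Harari and Szamuely [HS] use $H^3_{\rm nr}(X,\mathbb Q/\mathbb Z(2))$ and the sum of the local invariants at the closed points of a $p$-adic curve. Colliot-Thélène, Parimala and Suresh [CTPS] use the residue complex of a regular model.

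Over a number field, Colliot-Thélène and Sansuc [CTS80] raised the question whether the Brauer–Manin obstruction is the only one for geometrically rational surfaces. A positive answer is now conjectured for all rationally connected varieties. The corresponding problem over $F$ is the following. *Are the reciprocity obstructions the only ones for these varieties? If not, which obstruction is?*

To our knowledge, the general results so far concern homogeneous spaces.

- For torsors under tori over $p$-adic curves, the obstruction of [HS] is the only one.
- Harbater, Hartmann and Krashen [HHK09] proved a local-global principle with respect to patches for varieties with a transitive action of a connected rational linear group.
- $R$-equivalence enters for torsors under tori and constant reductive groups [CT+20, CT+22], and for flag varieties [GP].

The main results of this article are as follows.

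**(a)** Suppose that the residue field of $k$ is perfect of characteristic $\neq2$, for instance $k=\mathbb Q_p$ with $p$ odd. There is a geometrically rational surface $X$ over $k(t)$, without rational points, carrying a $0$-cycle of degree $1$ which is rationally equivalent to a rational point over every $k(t)_v$. No reciprocity obstruction, in any degree, explains the absence of rational points (Theorem 5.1 and Corollary 5.2).

**(b)** A smooth projective rationally connected $F$-variety has a rational point if and only if it has points over the patches which are $R$-equivalent over the branches (Theorem 3.1). There is no hypothesis on the residue field or on the reduction of the variety.

**(c)** Universal torsors on del Pezzo surfaces of degree $4$ over $F$ satisfy the Hasse principle with respect to $\Omega$ (Theorem 4.2). By (a), this fails for some conic bundle surfaces.

The proof of (b) uses no group action. It joins local points along an annulus by means of a very free rational curve. For (a), we adapt a shape of equation and a parity argument which Scavia, Tschinkel and Zhang [STZ, §§3–4] introduced to separate $R$-equivalence classes.

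### Conventions and notation

We write $\pi$ for a uniformizer of $k$ and $\kappa$ for its residue field. The valuation of $\bar k$ is $\operatorname{val}$, with $\operatorname{val}(\pi)=1$. We put $K=k(t)$. Rationally connected means geometrically rationally connected. For an integral affinoid $D$, we write $\mathcal O(D)$ for its Banach algebra and $\mathcal M(D)$ for the fraction field.

## 2. Background

This section recalls what we need on patches, rational curves, overconvergent functions and $0$-cycles.

### 2.1. Patches

Let $\mathcal C$ be a normal projective $\mathcal O$-model of $F$. Let $\mathcal P$ be a finite set of closed points which meets every component of the special fibre and contains all points where two components meet. Let $\mathcal U$ be the set of connected components of the complement of $\mathcal P$ in the special fibre. We call this a *patching system*.

For $P\in\mathcal P$, let $F_P$ be the fraction field of $\widehat{\mathcal O}_{\mathcal C,P}$. For $U\in\mathcal U$, let $F_U$ be the fraction field of the $\pi$-adic completion of the ring of functions regular along $U$. A *branch* at $P$ is a height one prime $\wp\ni\pi$ of $\widehat{\mathcal O}_{\mathcal C,P}$. It lies on a unique $U$, and the completion $F_\wp$ of $F_P$ at $\wp$ contains $F_U$.

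For $\mathcal C=\mathbb P^1_{\mathcal O}$ and $\mathcal P=\{\infty\}$, these three fields are
$$K_1=\operatorname{Frac}k\langle t\rangle,\qquad K_2=\operatorname{Frac}\mathcal O[[t^{-1}]],\qquad K_0=\text{the $\pi$-adic completion of }K_2 .$$

**Proposition 2.1** ([HHK15, Prop. 3.3], [HH, Lem. 6.2]). *For every patching system, $F$ is a finite extension of some $K=k(t)$ in such a way that there are compatible isomorphisms*
$$F\otimes_KK_1\cong\prod_UF_U,\qquad F\otimes_KK_2\cong\prod_PF_P,\qquad F\otimes_KK_0\cong\prod_\wp F_\wp .$$

The next lemma is known (cf. [HHKP]). We recall the argument.

**Lemma 2.2.** *Let $Z$ be an $F$-variety with $Z(F_v)\ne\emptyset$ for all $v\in\Omega$. Then, for some patching system, $Z$ has points over all the $F_U$ and $F_P$.*

*Proof.* Let $V\subset\Omega$ be defined by $v(\pi)>0$. It is the inverse limit of the special fibres of the models, and it is compact for the constructible topology.

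The henselized ring of $v\in V$ is the colimit of the henselized local rings of its centres. Hence there are a model $\mathcal C_v$ and an integral étale $\mathcal C_v$-scheme $\mathcal C'_v$ such that $Z$ has a point over the function field of $\mathcal C'_v$, and such that $\mathcal C'_v$ has a section over a reduced locally closed subscheme $T_v$ containing the centre of $v$.

Finitely many inverse images of the $T_v$ cover $V$. Take a model dominating the corresponding $\mathcal C_v$. Choose $\mathcal P$ so large that each $U$ maps into one of these $T_v$. Each $P$ also maps into one of them. By Hensel's lemma, the sections lift to the complete rings defining $F_U$ and $F_P$. ∎

### 2.2. Very free curves

Two rational points of a projective variety are *$R$-equivalent* if they are joined by a chain of morphisms from $\mathbb P^1$ defined over the ground field. A morphism $f:\mathbb P^1\to Y$ is *very free* if $f^*T_Y$ is ample. Then $H^1(\mathbb P^1,f^*T_Y(-2))=0$, so the evaluation map $\operatorname{Hom}(\mathbb P^1,Y)\to Y\times Y$ at $0$ and $\infty$ is smooth at $f$.

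**Theorem 2.3** (Kollár [Ko, Thm. 23]). *Let $Y$ be a smooth projective rationally connected variety over a large field $L$ of characteristic $0$, for instance a complete discretely valued field. If $y_1,y_2\in Y(L)$ are $R$-equivalent, there is a very free $L$-morphism $f:\mathbb P^1\to Y$ with $f(0)=y_1$ and $f(\infty)=y_2$.*

### 2.3. Overconvergent functions

Let $k\langle t\rangle^\dagger$ be the ring of power series with radius of convergence $>1$, and let $K_1^\dagger$ be its fraction field. Let $K_0^\dagger$ be the ring of Laurent series which converge and are bounded on some annulus $1<|t|<\rho$. We use the following facts.

1. The ring $K_0^\dagger$ is a henselian discretely valued field with completion $K_0$ [Ke, §15.1]. It contains $K_1^\dagger$ and $K_2$.
2. A solution in $k\langle t\rangle$ of a system of polynomial equations over $k[t]$ is a limit of solutions in $k\langle t\rangle^\dagger$ [Bo].
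3. A rigid meromorphic function on $\mathbb P^1_k$ belongs to $K$ (rigid GAGA).

### 2.4. Zero-cycles

Let $X$ be smooth and projective over a field $L$. Evaluation of an unramified cohomology class, or of a torsor under a torus, defines a homomorphism on $\mathrm{CH}_0(X)$ which is compatible with extensions of $L$ ([Me], [CTS77, Prop. 12]).

We shall obtain rational equivalences from $2$-descent on a hyperelliptic curve.

**Proposition 2.4** ([PS, Thm. 11.3]). *Let $L$ be a field of characteristic $0$. Let $C$ be the smooth projective curve $y^2=G(x)$, where $G\in L[x]$ is separable of even degree $\geq 6$, and suppose that $C(L)\neq\emptyset$. Let $\mathfrak m$ be the fibre of $C$ over $x=\infty$, and put $\mathcal A=L[T]/(G(T))$.*

*Let $E$ be a divisor of degree $0$ on $C$, supported away from $y=0$ and $x=\infty$. Write $E=\sum n_RR$ over $\bar L$. If*
$$\prod_R(T-x(R))^{n_R}\in L^\times\mathcal A^{\times2},$$
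*then $[E]\in2\operatorname{Pic}(C)+\mathbb Z\,\mathfrak m$.*

Indeed, by loc. cit., the kernel of this descent map on $\operatorname{Pic}^0(C)/2$ is generated by $2P-\mathfrak m$, for $P\in C(L)$.

## 3. Patching points on a rationally connected variety

The main result of this section is:

**Theorem 3.1.** *Let $X$ be a smooth projective rationally connected $F$-variety and let $X^\circ\subset X$ be open. Fix a patching system. The following are equivalent:*

*(i) $X^\circ(F)\neq\emptyset$;*

*(ii) there are points $x_U\in X^\circ(F_U)$ and $x_P\in X(F_P)$, for all $U$ and $P$, such that $x_U$ and $x_P$ are $R$-equivalent in $X(F_\wp)$ whenever $\wp$ is a branch at $P$ on $U$.*

The proof has three steps. We spread a very free curve joining the local points over an annulus. We evaluate it at a parameter which is very small on one boundary circle and very large on the other. We then remove the remaining error by a contraction.

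For $r_1<r_2$ in $|\bar k^\times|$, consider the admissible covering of $\mathbb P^1_k$ by
$$D_1=\{|t|\le r_1\},\qquad W=\{r_1\le|t|\le r_2\},\qquad D_2=\{|t|\ge r_2\}.$$
The overlaps are the circles $S_i=\{|t|=r_i\}$.

**Lemma 3.2.** *Let $i\in\{1,2\}$ and $0\neq h\in\mathcal O(D_i)$. There are bounded $k$-linear maps $\lambda:\mathcal O(S_i)\to\mathcal O(W)$ and $\mu:\mathcal O(S_i)\to\mathcal O(D_i)$ such that $f=\lambda(f)+h\mu(f)$ on $S_i$ for every $f$.*

*Proof.* By symmetry, take $i=1$. Split the Laurent series as $f=f_++f_-$, where $f_-$ collects the negative powers. Then $f_+\in\mathcal O(D_1)$, and $f_-$ extends to $W$ with the same norm. Weierstrass division gives $f_+=hq+g$, where $g$ is a polynomial of bounded degree, and where $q$ and $g$ are bounded linear functions of $f_+$. Put $\lambda(f)=f_-+g$ and $\mu(f)=q$. ∎

**Lemma 3.3.** *Let $Q\in K[z_1,\dots,z_N,s]$. Let $(a,b)\in\mathcal M(D_i)^N\times\mathcal M(D_i)$ be a zero of $Q$ with $\partial_sQ(a,b)\ne0$. There is $0\ne h\in\mathcal O(D_i)$ with the following property. For all sufficiently small $w\in\mathcal O(D_i)^N$, there is $\sigma(w)\in\mathcal O(D_i)$ such that*
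$$Q\big(a+h^2w,\;b+h\sigma(w)\big)=0,$$
*and $\sigma(w)\to0$ as $w\to0$.*

*Proof.* Let $h$ be a common denominator of the Taylor coefficients of $Q/\partial_sQ(a,b)$ at $(a,b)$. After division by $h\,\partial_sQ(a,b)$, the equation reads $\sigma=\ell(w)+q(w,\sigma)$. Here $\ell$ is linear, $q$ is a polynomial all of whose terms have degree $\ge2$, and both have coefficients in $\mathcal O(D_i)$. For small $w$, the right-hand side is a contraction in $\sigma$ on a small ball. ∎

**Proposition 3.4.** *Let $Y$ and $M$ be smooth $K$-varieties and let $\Psi:M\times\mathbb P^1\to Y$ be a morphism. Put $\Psi_1=\Psi(-,0)$ and $\Psi_2=\Psi(-,\infty)$, and suppose that $(\Psi_1,\Psi_2):M\to Y\times Y$ is smooth.*

*Let $y_1\in Y(K_1^\dagger)$, $y_2\in Y(K_2)$ and $m\in M(K_0^\dagger)$ satisfy $\Psi_i(m)=y_i$ for $i=1,2$. Then every open subset of $Y$ containing $y_1$ has a $K$-point.*

*Proof.* Choose affine neighbourhoods $Y_i$ of $y_i$, with $Y_1$ inside the given open set. We may assume that $Y_i$ is a principal open subset of a hypersurface $Q_i(z,s)=0$ in $\mathbb A^{N+1}$ on which $\partial_sQ_i$ is invertible. Let $z^{(i)}:Y_i\to\mathbb A^N$ be the étale projection.

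Shrink $M$ to an affine neighbourhood of $m$ such that $\Psi_i(M)\subset Y_i$ and such that there is an étale map of the form
$$(z^{(1)}\Psi_1,\ z^{(2)}\Psi_2,\ z'):M\longrightarrow\mathbb A^N\times\mathbb A^N\times\mathbb A^{N'}.\tag{3.1}$$

Let $\tau$ be the coordinate on $\mathbb P^1$, and put $\tau_1=\tau$, $\tau_2=\tau^{-1}$. The open set $\Psi^{-1}(Y_i)$ contains $\{\tau_i=0\}$. It therefore contains $\{g_i\neq0\}$ for some $g_i\in1+\tau_iK[M][\tau_i]$. On that set,
$$z^{(i)}\Psi=z^{(i)}\Psi_i+\tau_ie_i,\qquad e_i\in K[M][\tau_i,g_i^{-1}]^N.\tag{3.2}$$

These affine varieties and maps spread out over $k[t,1/\Delta]$ for some nonzero polynomial $\Delta$, and the étale maps remain étale. Choose $1<r_1<r_2$ so close to $1$ that:

- $\Delta$ is invertible on $W$, and $m\in M(\mathcal O(W))$;
- $y_i\in Y_i(\mathcal M(D_i))$;
- $\Psi_i(m)=y_i$ on $S_i$.

In particular $y_i|_{S_i}\in Y_i(\mathcal O(S_i))$. Apply Lemma 3.3 to $y_i$. It gives an element $h_i$ and, for small $w$, points $y_i(w)$ with
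$$z^{(i)}(y_i(w))=z^{(i)}(y_i)+h_i^2w.$$
Their coordinates tend to those of $y_i$ in $\mathcal O(S_i)$ as $w\to0$, so these points lie in $Y_i$. Let $\lambda_i,\mu_i$ be given by Lemma 3.2 for $h_i^2$.

Apply the inverse function theorem to (3.1) over $\mathcal O(W)$. For $\beta=(\beta_1,\beta_2)$ in a small closed ball $\mathbb B\subset\mathcal O(W)^{2N}$, we obtain a point $m(\beta)\in M(\mathcal O(W))$ whose image under (3.1) is that of $m$ translated by $(\beta_1,\beta_2,0)$. The map $\beta\mapsto m(\beta)$ is bounded and Lipschitz, and $m(0)=m$.

All these choices are now fixed. Take $a\ge1$ and $c\in k^\times$ with $r_1^a<|c|<r_2^a$, and put
$$\tau=(t^a/c)^j\in\mathcal O(W)^\times .$$
Then $\eta=\max_i\|\tau_i\|_{S_i}$ tends to $0$ as $j\to\infty$. For small $\eta$, the function $g_i(m(\beta),\tau_i)$ is close to $1$ on $S_i$, uniformly in $\beta$. Hence the map
$$E_i:\mathbb B\to\mathcal O(S_i)^N,\qquad E_i(\beta)=\tau_i\,e_i(m(\beta),\tau_i),$$
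is well defined, and its norm and Lipschitz constant are $O(\eta)$.

For large $j$, the map
$$\beta\longmapsto\big(-\lambda_1E_1(\beta),\,-\lambda_2E_2(\beta)\big)$$
is therefore a contraction of $\mathbb B$. Let $\beta$ be its fixed point and put $w_i=\mu_iE_i(\beta)$. Then $\beta$ and $w_i$ are $O(\eta)$, and
$$\beta_i+E_i(\beta)=h_i^2w_i\quad\text{on }S_i .$$

By (3.2), the points $\Psi(m(\beta),\tau)$ and $y_i(w_i)$ of $Y_i(\mathcal O(S_i))$ have the same image under $z^{(i)}$. Both tend to $y_i$ as $j\to\infty$. Since $z^{(i)}$ is étale, it is injective on a neighbourhood of $y_i$ in $Y_i(\mathcal O(S_i))$. So the two points coincide for large $j$.

We have found points of $Y$ over $\mathcal M(D_1)$, $\mathcal M(W)$ and $\mathcal M(D_2)$ which agree over $\mathcal M(S_1)$ and $\mathcal M(S_2)$. They lie above the same scheme-theoretic point, which belongs to $Y_1$. Their coordinates in $Y_1$ glue to meromorphic functions on $\mathbb P^1_k$, and so define a point of $Y_1(K)$. ∎

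*Proof of Theorem 3.1.* Only (ii) ⇒ (i) needs an argument. Choose $K\subset F$ as in Proposition 2.1. The Weil restriction $Y=R_{F/K}X$ is smooth, projective and rationally connected, and $Y^\circ=R_{F/K}X^\circ$ is open in $Y$. The points in (ii) define $y_1\in Y^\circ(K_1)$ and $y_2\in Y(K_2)$, which are $R$-equivalent over $K_0$.

By Theorem 2.3, they are joined by a very free curve over $K_0$. Let $M\subset\operatorname{Hom}_K(\mathbb P^1,Y)$ be an open subscheme of finite type which contains this curve and consists of very free curves. Let $\Psi$ be the evaluation map. Then $(\Psi_1,\Psi_2)$ is smooth, so the image of $M(K_0)$ in $Y(K_0)^2$ is open.

Apply §2.3(2) to homogeneous coordinates of $y_1$. We may thus assume that $y_1\in Y^\circ(K_1^\dagger)$, with $(y_1,y_2)$ still in this image. The fibre of $M$ over $(y_1,y_2)$ is then a smooth $K_0^\dagger$-variety with a $K_0$-point. By §2.3(1), it has a $K_0^\dagger$-point. Proposition 3.4 now gives $X^\circ(F)=Y^\circ(K)\ne\emptyset$. ∎

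## 4. Universal torsors on quartic del Pezzo surfaces

In this section we consider varieties for which the compatibility condition of Theorem 3.1 is automatic.

**Proposition 4.1.** *Let $X$ be a smooth projective rationally connected $F$-variety and let $X^\circ\subset X$ be open. Suppose that $X(F_\wp)/R$ has at most one element for every branch $\wp$ of every model. If $X^\circ(F_v)\ne\emptyset$ for all $v\in\Omega$, then $X^\circ(F)\neq\emptyset$.*

*Proof.* Combine Lemma 2.2 and Theorem 3.1. ∎

**Theorem 4.2.** *Let $X$ be a del Pezzo surface of degree $4$ over $F$ and let $\mathcal T\to X$ be a universal torsor. If $\mathcal T(F_v)\neq\emptyset$ for all $v\in\Omega$, then $\mathcal T(F)\ne\emptyset$.*

*Proof.* Let $\mathcal T^c$ be a smooth projective compactification of $\mathcal T$. It is geometrically rational. Suppose that $\mathcal T^c(F_\wp)\neq\emptyset$. Then $\mathcal T(F_\wp)\ne\emptyset$, because $F_\wp$ is complete.

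By a theorem of Tschinkel and Zhang [TZ, Thm. 1.1], a universal torsor on a quartic del Pezzo surface over a field of characteristic $0$ is rational as soon as it has a rational point. The set of $R$-equivalence classes is a birational invariant of smooth projective varieties in characteristic $0$ [CTS77, Prop. 10]. So $\mathcal T^c(F_\wp)/R$ has one element, and Proposition 4.1 applies. ∎

## 5. Conic bundle surfaces

In this section $\kappa$ is perfect of characteristic $\ne2$, and $F=K=k(t)$. The main result is:

**Theorem 5.1.** *There exist a smooth projective conic bundle surface $X\to\mathbb P^1_K$ and a class $z\in\mathrm{CH}_0(X)$ of degree $1$ such that:*

*(1) for every $v\in\Omega$ there is $P_v\in X(K_v)$ with $[P_v]=z$ in $\mathrm{CH}_0(X_{K_v})$;*

*(2) $X(K)=\emptyset$.*

*Proof.* Take the surface (5.2) below, and apply Propositions 5.5 and 5.9. ∎

**Corollary 5.2.** *For every $\alpha\in H^i_{\rm nr}(X,M)$, the family $(\alpha(P_v))_{v\in\Omega}$ comes from $H^i(K,M)$. In particular, $X$ has no reciprocity obstruction. Moreover, some universal torsor on $X$ has points over all the $K_v$ but has no $K$-point.*

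*Proof.* By §2.4, this family is the image of $\alpha(z)$. Since $X$ has a $0$-cycle of degree $1$, it has a universal torsor [CTS87, §2.2]. After twisting, its value at $z$ is zero. Its fibre at each $P_v$ is then trivial. It has no $K$-point because $X$ has none. ∎

### 5.1. Construction

Fix an odd prime $n\neq\operatorname{char}\kappa$. For $\xi\ne0,1$, let $Z(\xi)$ be the set of the $2n$ solutions $\zeta$ of
$$\Big(\frac{1-\zeta^n}{1+\zeta^n}\Big)^2=\xi .$$
This set is stable under inversion and under multiplication by $\mu_n$.

**Lemma 5.3.** *There is $\Phi\in\mathcal O[T]$ of degree $m\geq2$, with $\Phi(0)=1$, such that:*

*(i) its reduction $\bar\Phi$ is separable of degree $m$, and $\bar\Phi(1)\ne0$;*

*(ii) for every root $\xi$ of $\Phi$ and every $\zeta\in Z(\xi)$, the elements $1-\zeta$ and $1-\zeta^{\pm n}$ belong to $k(\xi)^{\times2}$;*

*(iii) $\Phi(1)\in k^{\times2}$.*

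*Proof.* Put $\zeta=1-s^2$ and $R(s,T)=(1-\zeta^n)^2-T(1+\zeta^n)^2$. As a polynomial in $s$, this is separable over $\kappa(T)$.

A finite Galois extension of $\kappa(T)$ has infinitely many totally split primes. Indeed, take the minimal polynomial of an integral primitive element. Euclid's argument gives infinitely many primes dividing its values on $\kappa[T]$, and those prime to the discriminant split.

Choose two distinct monic irreducible polynomials in $\kappa[T]$, different from $T$ and $T-1$, modulo which $R$ splits into distinct linear factors. Lift them to monic polynomials over $\mathcal O$. Let $\Phi$ be their product, divided by its constant term. Then (i) holds.

By Hensel's lemma, $R(s,\xi)$ splits over $k(\xi)$. So every $1-\zeta$ is a square in $k(\xi)$. The identity $1-\zeta^n=\prod_{\omega\in\mu_n}(1-\omega\zeta)$ gives the rest of (ii). Finally,
$$1-\xi^{-1}=\frac{4}{(1-\zeta^n)(1-\zeta^{-n})}$$
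is a square in $k(\xi)$. Since $\Phi(1)=\prod_\xi(1-\xi^{-1})$, taking norms gives (iii). ∎

Put $d=1+\pi/t$. Define $A,B\in\mathbb Z[t,d][x]$ and $G\in\mathcal O[t,d][x]$ by
$$A\pm B\sqrt d=(1\pm t\sqrt d)(x\pm\sqrt d)^n,\qquad G=A^{2m}\,\Phi\big(dB^2/A^2\big).\tag{5.1}$$
The polynomials $A$ and $B$ have degree $n$ and are coprime, and $B$ is separable. The polynomial $G$ has degree $2nm$ and leading coefficient $\Phi(dt^2)$.

Let $G_0\in\kappa[x]$ be obtained from $G$ by reducing modulo $\pi$ and setting $t=0$, $d=1$. It is monic. Its roots are the $2nm$ distinct elements $(1+\zeta)/(1-\zeta)$, for $\zeta\in Z(\bar\xi)$ and $\bar\Phi(\bar\xi)=0$. It follows that $G$ and $G+\pi t$ are separable.

Thus the equation
$$y_0^2=G(x)\,y_1^2+\pi\big(G(x)+\pi t\big)\,y_2^2\tag{5.2}$$
defines a smooth projective conic bundle $X\to\mathbb P^1_K$. At $x=\infty$, both coefficients are read as binary forms of degree $2nm$. The surface $X$ contains the hyperelliptic curve $C=\{y_2=0\}$, with equation $y^2=G(x)$.

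Let $D$ be the divisor of degree $n$ on $C$ given by $B(x)=0$ and $y=A(x)^m$. With $\mathfrak m$ as in Proposition 2.4, put
$$z=D-\tfrac{n-1}{2}\,\mathfrak m\in\mathrm{CH}_0(X).$$

**Example.** For $k=\mathbb C((\pi))$, one may take $n=3$ and $\Phi=(1-2T)(1-3T)$.

### 5.2. Local points

**Lemma 5.4.** *Let $L/K$ be a field extension which contains $\sqrt d$ or a root of $B$. Then there is $P\in C(L)$ with $[P]=z$ in $\mathrm{CH}_0(X_L)$.*

*Proof.* If $\sqrt d\in L$, put $x_P=\sqrt d$, so that $G(x_P)=A(x_P)^{2m}\Phi(1)$. Otherwise let $x_P=\rho$ be a root of $B$ in $L$, so that $G(x_P)=A(\rho)^{2m}$. In both cases $G(x_P)$ is a nonzero square, and $x_P$ lifts to a point $P\in C(L)$.

We claim that
$$B(T)/(T-x_P)^n\in L^\times\mathcal A^{\times2},\qquad\text{where }\mathcal A=L[T]/(G(T)).\tag{5.3}$$
Let $\theta$ be a root of $G$. Put $\lambda=\sqrt d\,B(\theta)/A(\theta)$. Then $\xi=\lambda^2$ is a root of $\Phi$ lying in $L(\theta)$. Put also $w(x)=(x-\sqrt d)/(x+\sqrt d)$. By (5.1),
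$$\frac{1-t\sqrt d}{1+t\sqrt d}\;w(\theta)^n=\frac{1-\lambda}{1+\lambda}.\tag{5.4}$$

In the first case, choose $\zeta\in Z(\xi)$ with $\zeta^n=(1-\lambda)/(1+\lambda)$. Then
$$\frac{B(\theta)}{(\theta-\sqrt d)^n}=\frac{1-t\sqrt d}{\sqrt d}\cdot\frac{\lambda}{1-\lambda}=-\frac{1-t\sqrt d}{2\sqrt d}\,(1-\zeta^{-n}).$$

In the second case, the equation $B(\rho)=0$ gives $w(\rho)^n=(1+t\sqrt d)/(1-t\sqrt d)$. By (5.4), the element $\zeta=w(\theta)/w(\rho)$ belongs to $Z(\xi)$. We have
$$B(\theta)=\frac{(1+t\sqrt d)(\theta+\sqrt d)^n}{2\sqrt d}\,(1-\zeta^n),\qquad 1-\zeta=\frac{2\sqrt d\,(\rho-\theta)}{(\theta+\sqrt d)(\rho-\sqrt d)} .$$
Since $A(\rho)=(1-t\sqrt d)(\rho-\sqrt d)^n$, it follows that
$$\frac{B(\theta)}{(\rho-\theta)^n}=\frac{(4d)^{(n-1)/2}(1-t^2d)}{A(\rho)}\cdot\frac{1-\zeta^n}{(1-\zeta)^n}.$$

In each case, the first factor lies in $L^\times$ and does not depend on $\theta$. The second factor is a square in $k(\xi)\subset L(\theta)$, by Lemma 5.3(ii). This proves (5.3). By Proposition 2.4,
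$$D-nP\in2\operatorname{Pic}(C_L)+\mathbb Z\,\mathfrak m.$$

Let $R$ be a closed point of $C_L$. Over its residue field, $R$ and its hyperelliptic conjugate are rational points on the same reduced conic. They are therefore rationally equivalent on $X$. Their sum is linearly equivalent to $\mathfrak m$ on $C$. Pushing forward to $L$ gives $2R=\deg(R)\,\mathfrak m$ in $\mathrm{CH}_0(X_L)$.

Hence $D-nP$ is a multiple of $\mathfrak m$ in $\mathrm{CH}_0(X_L)$. It has degree zero, so it vanishes. Thus $z=nP-(n-1)P=P$. ∎

**Proposition 5.5.** *For every $v\in\Omega$, there is $P_v\in X(K_v)$ with $[P_v]=z$.*

*Proof.* The field $K_v$ carries a henselian valuation $v'$ whose ring contains $\mathcal O$ and for which $v'(\pi)>0$. If $v(\pi)>0$, take $v'=v$. Otherwise $v$ is trivial on $k$, and we compose it with the valuation of its residue field, which is a finite extension of $k$.

If $v'(\pi/t)>0$, then $d$ is a square in $K_v$ by Hensel's lemma.

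Otherwise $v'(t)>0$, and so $\delta=t^2d=t^2+\pi t$ has positive valuation. For $x=1/(t\sigma)$, we have
$$\frac{B(x)}{t\,x^n}=\frac{(1+\sqrt\delta)(1+\sigma\sqrt\delta)^n-(1-\sqrt\delta)(1-\sigma\sqrt\delta)^n}{2\sqrt\delta}\in1+n\sigma+\delta\,\mathbb Z[\delta,\sigma].$$
By Hensel's lemma, this polynomial has a root $\sigma\equiv-1/n$. So $B$ has a root in $K_v$.

In both cases Lemma 5.4 applies. ∎

### 5.3. Absence of rational points

For real $r\in[0,1]$, let $v_r$ be the valuation of $K$ given by
$$v_r\Big(\sum a_jt^j\Big)=\min_j\big(\operatorname{val}(a_j)+jr\big).$$
If $r$ is irrational, its residue field is $\kappa$. If $r=a/e$ in lowest terms, its residue field is $\kappa(u)$, where $u$ is the class of $t^e/\pi^a$.

Suppose that $X$ has a $K$-point, lying above $x\in\mathbb P^1(K)$. Let $x_r$ be the reduction of $x$ at $v_r$. We shall show that $x_r$ is independent of $r$ and that $x_0\neq x_1$. We use three times the fact that every map from $\mathbb P^1$ to a smooth projective curve of positive genus is constant.

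**Lemma 5.6.** *We have $x_0\in\{1,-1\}$ and $x_1\in\{0,\infty\}$.*

*Proof.* For $r=0,1$, the element $\pi$ is a uniformizer of $v_r$, and $v_r(\pi t)>0$. Evaluate the binary forms $G$ and $G+\pi t$ at primitive coordinates of $x$. The values $g$ and $g'$ have the same reduction.

If this reduction were a nonsquare, the conic $y_0^2=gy_1^2+\pi g'y_2^2$ would have no primitive solution. So $\bar g$ is a square, possibly zero.

Let $r=0$. The residue field is $\kappa(t)$, and $\bar d=1$. Put $\lambda=\bar B(x_0)/\bar A(x_0)$. Either $\lambda=\infty$, or $\bar\Phi(\lambda^2)$ is a square in $\kappa(t)$. The curve $y^2=\bar\Phi(\lambda^2)$ has genus $m-1\geq1$, so $\lambda$ is constant. By (5.1),
$$\frac{1-t}{1+t}\Big(\frac{x_0-1}{x_0+1}\Big)^n=\frac{1-\lambda}{1+\lambda}\in\mathbb P^1(\kappa).$$
If $x_0\neq\pm1$, the order of the left-hand side at $t=1$ is congruent to $1$ modulo $n$. This is impossible.

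Let $r=1$. The residue field is the rational function field $\kappa(\bar d)$, and $\bar t=0$. Put $s=\sqrt{\bar d}$. The same argument over $\kappa(s)$ shows that $\lambda=s\bar B(x_1)/\bar A(x_1)$ is constant.

The element $w=(x_1-s)/(x_1+s)\in\kappa(s)^\times$ satisfies $w^n=(1-\lambda)/(1+\lambda)$, so it is constant too. The automorphism $s\mapsto-s$ sends $w$ to $w^{-1}$. Hence $w=\pm1$, that is, $x_1\in\{\infty,0\}$. ∎

**Lemma 5.7.** *Let $r=a/e$ be in lowest terms, and let $f\in K^\times$ satisfy $v_r(f)=0$. Suppose that, for every closed point $Q\in\mathbb A^1_k$ with $\operatorname{val}(t(Q))=r$ and $\operatorname{ord}_Q(f)$ odd, the ramification index $e_Q$ of $k(Q)/k$ is divisible by $2e$. Then the reduction of $f$ is a square in $\bar\kappa(\sqrt u)$.*

*Proof.* Factor $f$ as a constant times a product of powers of minimal polynomials $M_Q(t)$. If $\operatorname{val}(t(Q))\ne r$, then $M_Q$ is a monomial times a $v_r$-unit with reduction $1$.

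Suppose that $\operatorname{val}(t(Q))=r$, and let $f_Q$ be the residue degree of $k(Q)/k$. Then $e$ divides $e_Q$, and $M_Q/M_Q(0)$ reduces to a polynomial in $u$ of degree $e_Qf_Q/e$. The roots of this polynomial are the conjugates of the reduction of $t(Q)^e/\pi^a$.

Up to a constant, it is therefore a power of an irreducible polynomial whose degree divides $f_Q$. The exponent is a multiple of $e_Q/e$. It is even if $\operatorname{ord}_Q(f)$ is odd.

So the reduction of $f$ has the form $c\,u^jg(u)^2$, with $c\in\kappa^\times$. ∎

The next lemma is a variant of [STZ, Prop. 3.1].

**Lemma 5.8.** *For $0<r<1$, we have $x_r\in\mathbb P^1(\kappa)$.*

*Proof.* We may assume that $r=a/e$ is rational, in lowest terms. Suppose that $x_r$ is not constant. Then $f_1=G(x)$ and $f_2=G(x)+\pi t$ are $v_r$-units, both with reduction $G_0(x_r)$. The conic $y_0^2=f_1y_1^2+\pi f_2y_2^2$ has a $K$-point.

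Let $Q$ be a closed point with $\operatorname{val}(t(Q))=r$. The coefficients of $G$ are regular at $Q$. Its leading coefficient $\Phi(dt^2)$ does not vanish at $Q$, since its value there reduces to $1$. As $G$ has even degree, a pole of $f_i$ at $Q$ has even order.

If $f_1$ has a zero of odd order at $Q$, solubility of the conic forces $\pi f_2(Q)=\pi^2t(Q)$ to be a square in $k(Q)$. Hence $a\,e_Q/e$ is even.

If $f_2$ has a zero of odd order at $Q$, then $f_1(Q)=-\pi t(Q)$ is a square in $k(Q)$. Hence $(a+e)\,e_Q/e$ is even.

At least one of $a$ and $a+e$ is odd. So Lemma 5.7 applies to $f_1$ or to $f_2$, and $G_0(x_r)$ is a square in $\bar\kappa(\sqrt u)$. This gives a nonconstant map from $\mathbb P^1$ to the curve $y^2=G_0(x)$, which has genus $nm-1>0$. This is a contradiction. ∎

**Proposition 5.9.** *We have $X(K)=\emptyset$.*

*Proof.* Keep the assumption that $X(K)\neq\emptyset$. By Lemmas 5.6 and 5.8, the rule $r\mapsto x_r$ defines a map $[0,1]\to\mathbb P^1(\kappa)$.

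Its fibres are defined by the conditions $v_r(x-c)>0$, for $c\in\mathcal O$, and $v_r(x)<0$. These conditions are open, since $r\mapsto v_r(f)$ is continuous for $f\in K^\times$. The interval is connected, so the map is constant. But $x_0\ne x_1$ by Lemma 5.6. ∎

## References

[Bo] S. Bosch, *A rigid analytic version of M. Artin's theorem on analytic equations*, Math. Ann. 255 (1981).

[CT+20] J.-L. Colliot-Thélène, D. Harbater, J. Hartmann, D. Krashen, R. Parimala, V. Suresh, *Local-global principles for tori over arithmetic curves*, Algebr. Geom. 7 (2020).

[CT+22] The same authors, *Local-global principles for constant reductive groups over semi-global fields*, Michigan Math. J. 72 (2022).

[CTPS] J.-L. Colliot-Thélène, R. Parimala, V. Suresh, *Lois de réciprocité supérieures et points rationnels*, Trans. Amer. Math. Soc. 368 (2016).

[CTS77] J.-L. Colliot-Thélène, J.-J. Sansuc, *La R-équivalence sur les tores*, Ann. Sci. École Norm. Sup. 10 (1977).

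[CTS80] J.-L. Colliot-Thélène, J.-J. Sansuc, *La descente sur les variétés rationnelles*, Journées de géométrie algébrique d'Angers, 1980.

[CTS87] J.-L. Colliot-Thélène, J.-J. Sansuc, *La descente sur les variétés rationnelles II*, Duke Math. J. 54 (1987).

[GP] P. Gille, R. Parimala, *A local-global principle for twisted flag varieties*, arXiv preprint (2023).

[HH] D. Harbater, J. Hartmann, *Patching over fields*, Israel J. Math. 176 (2010).

[HHK09] D. Harbater, J. Hartmann, D. Krashen, *Applications of patching to quadratic forms and central simple algebras*, Invent. Math. 178 (2009).

[HHK15] D. Harbater, J. Hartmann, D. Krashen, *Local-global principles for torsors over arithmetic curves*, Amer. J. Math. 137 (2015).

[HHKP] D. Harbater, J. Hartmann, V. Karemaker, F. Pop, *A comparison between obstructions to local-global principles over semiglobal fields*, Contemp. Math. 767 (2021).

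[HS] D. Harari, T. Szamuely, *Local-global questions for tori over $p$-adic function fields*, J. Algebraic Geom. 25 (2016).

[Ke] K. Kedlaya, *$p$-adic differential equations*, Cambridge University Press, 2010.

[Ko] J. Kollár, *Specialization of zero cycles*, Publ. Res. Inst. Math. Sci. 40 (2004).

[Me] A. Merkurjev, *Unramified elements in cycle modules*, J. London Math. Soc. 78 (2008).

[PS] B. Poonen, E. Schaefer, *Explicit descent for Jacobians of cyclic covers of the projective line*, J. reine angew. Math. 488 (1997).

[STZ] F. Scavia, Yu. Tschinkel, Z. Zhang, *Stably irrational universal torsors over geometrically rational surfaces*, arXiv:2612.51127.

[TZ] Yu. Tschinkel, Z. Zhang, *Universal torsors over quartic del Pezzo surfaces and stable rationality*, arXiv:2608.20029.
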